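# Sharp exponential integrability for the Carleson operator and the partial sums of Fourier series

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the best exponent in Hunt's exponential estimate for the maximal partial sum of the Fourier series of a bounded function, and the exact order of the corresponding tail. It follows that the best constant in the Carleson–Hunt $L^p$ inequality is $\frac4{\pi^2}p-\frac2{\pi^2}\log p+O(1)$ as $p\to\infty$. We prove companion results for Fourier integrals with no restriction on the support, for the Carleson operator, and for maximally modulated Riesz transforms on $\mathbb R^n$.

## 1. Introduction and main results

By a theorem of Adams [A], the Riesz potential of order $\alpha\in(0,n)$ of a compactly supported function in $L^{n/\alpha}$ is exponentially integrable, with an explicit best constant. Fontana and Morpurgo [FM] proved inequalities of this kind on all of $\mathbb R^n$, for convolution operators $T$ whose kernel behaves like $g(x/|x|)|x|^{\alpha-n}$ near the origin. The best coefficient of $|Tf|^{n/(n-\alpha)}$ in the exponential is
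$$n\Big(\int_{S^{n-1}}|g|^{\frac n{n-\alpha}}\Big)^{-1}.\tag{1}$$
This constant depends only on the size of the kernel, and it is reached through O'Neil's rearrangement inequality.

At the endpoint $\alpha=0$ the data are bounded functions, and estimates based on size alone are no longer available. Still, for the Hilbert transform (1) returns $\pi/2$, which is Zygmund's sharp exponent [Z, Ch. VII].

The operator of order zero that concerns us here is
$$Mf(x)=\sup_{N\ge0}|s_Nf(x)|,$$
where $s_Nf$ is the $N$-th symmetric partial sum of the Fourier series of $f$ on $\mathbb T=[-\pi,\pi)$. Building on Carleson's work [C], Hunt [H] proved that $\|Mf\|_p\le Cp\|f\|_p$ for $p\ge2$, and that for some $\gamma>0$
$$\int_{\mathbb T}e^{\gamma Mf}\,dx\le C\qquad\text{whenever }|f|\le1.\tag{2}$$

How large can $\gamma$ be? If we apply (1) formally to the Dirichlet kernel, replacing $|\sin|$ by its mean value, we get $\pi^2/4$. This is the reciprocal of the coefficient in the Lebesgue constants $\frac4{\pi^2}\log N+O(1)$. That computation involves a single partial sum, whereas in (2) the index $N$ may depend arbitrarily on $x$. Our first theorem shows that this freedom does not change the answer.

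**Theorem 1.** *There is an absolute constant $C$ such that, for every measurable $f:\mathbb T\to\mathbb C$ with $|f|\le1$,*
$$\big|\{Mf>t\}\big|\le C\,t^{-1/2}e^{-\pi^2t/4},\qquad t\ge1,\tag{3}$$
*and*
$$\int_{\mathbb T}\exp\Big[\theta\,\frac{\pi^2}4\,Mf(x)\Big]dx\le C(1-\theta)^{-1/2},\qquad0<\theta<1.\tag{4}$$
*Both inequalities are sharp: for each $t$, and for each $\theta$, they are reversed for a suitable $f$, with a smaller positive absolute constant. There is also an $f$ with $|f|\le1$ for which the integral in (4) is infinite when $\theta=1$.*

We will deduce Theorem 1 from a result on the line. For $f\in L^r(\mathbb R)$, $1<r<\infty$, and $\xi\in\mathbb R$, let
$$H_\xi f(x)=\frac1\pi\,\mathrm{p.v.}\!\int f(x-y)\frac{e^{i\xi y}}y\,dy,\qquad S_\xi f(x)=\int f(x-y)\frac{\sin\xi y}{\pi y}\,dy .$$
Thus $H=H_0$ is the Hilbert transform, and $S_\xi=\frac1{2i}(H_\xi-H_{-\xi})$ is the partial Fourier integral. The Carleson operator and the maximal partial Fourier integral are
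$$\mathcal Cf=\sup_{\xi}|H_\xi f|,\qquad \mathcal Sf=\sup_{\xi}|S_\xi f| .$$
As in [FM], one would like estimates that do not involve the support of $f$. Here any finite $L^r$ norm can take its place.

**Theorem 2.** *Let $1<r<\infty$. There is $C_r$ such that, for all $f\in L^r(\mathbb R)$ with $|f|\le1$ and all $t\ge1$,*
$$\big|\{\mathcal Cf>t\}\big|\le C_r\,e^{-\pi t/2}\,\|f\|_r^r,\tag{5}$$
$$\big|\{\mathcal Sf>t\}\big|\le C_r\,t^{-1/2}e^{-\pi^2t/4}\,\|f\|_r^r.\tag{6}$$
*For each $t$, each inequality is reversed for a suitable $f\neq0$, with a positive absolute constant.*

So the Carleson operator obeys the same tail bound as the Hilbert transform, up to a constant factor. The one-sided operator $\sup_\xi\big|\frac1{2\pi}\int_{-\infty}^\xi\hat f(\eta)e^{i\eta x}d\eta\big|$ differs from $\frac12\mathcal Cf$ by at most $\frac12|f|$, so its sharp exponent is $\pi$.

Theorem 2 gives a substitute for O'Neil's inequality. Let $f^*$ be the nonincreasing rearrangement of $|f|$, and let $f^{**}(\tau)=\frac1\tau\int_0^\tau f^*$.

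**Theorem 3.** *Let $(T,A,\kappa)$ be either $(\mathcal C,\frac2\pi,0)$ or $(\mathcal S,\frac4{\pi^2},\frac12)$, and let $1<r,p<\infty$. For all $f\in L^p(\mathbb R)$ and $\tau>0$,*
$$(Tf)^{**}(\tau)\le A\int_\tau^\infty\Big(1-\frac\kappa{1+\log(s/\tau)}\Big)f^*(s)\frac{ds}s+C_r\,\tau^{-1/r}\int_0^\tau f^*(s)\,s^{1/r}\frac{ds}s.\tag{7}$$
*The constant $A$ cannot be decreased and, with this $A$, the constant $\kappa$ cannot be increased.*

For the Hilbert transform, a rearrangement inequality with the leading constant $2/\pi$ is due to O'Neil and Weiss [OW]. From (7) we obtain the best constants in the Carleson–Hunt theorem for $p\ge 2$, up to a bounded error.

**Corollary 4.** *Uniformly for $2\le p<\infty$,*
$$\|M\|_{L^p\to L^p}=\frac4{\pi^2}\,p-\frac2{\pi^2}\log p+O(1),\qquad\|\mathcal C\|_{L^p\to L^p}=\frac2\pi\,p+O(1).$$
*The first formula holds also for $\|\mathcal S\|_{L^p\to L^p}$ and for $\sup_N\|s_N\|_{L^p\to L^p}$.*

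In particular, the norm of $M$ exceeds the supremum of the norms of the individual partial sums by at most an absolute constant. We do not compute these norms exactly, and our method gives no new information as $p\to1$.

Sharp constants are known for several linear operators of order zero. For the Hilbert transform they are due to Zygmund, Stein–Weiss [SW] and Pichorides [P]; see [NV] for recent work on its exponential integrability. The norms of the Riesz transforms were found by Iwaniec–Martin [IM]. For the Beurling transform the exponential constant is due to Astala [As], and the $L^p$ norm was recently determined in [AAB].

For the Carleson operator, the proofs of Hunt, Fefferman [F] and Lacey–Thiele [LT] lose constant factors at many steps. So do the distributional estimates in [GTT] and the sparse bounds in [DL]. To our knowledge, the best exponent in (2) had not been determined, nor had the existence of $\lim_{p\to\infty}\|M\|_{L^p\to L^p}/p$.

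We do not try to follow the constants through any of these proofs. We show instead that $\mathcal Cf$ is bounded pointwise, *with coefficient one*, by an absolute constant plus a supremum of localized linear operators. Time-frequency analysis enters only through the variational Carleson theorem [OSTTW], which we use to count these operators. Its constant then appears as a factor in front of the exponential, and never in the exponent.

The remaining sections are as follows.

- *Section 2.* Statement of the domination theorem (Theorem 5).
- *Sections 3 and 4.* Preliminary lemmas and proof of Theorem 5.
- *Section 5.* Sharp estimates for one frequency, and proof of the inequalities in Theorems 1 and 2.
- *Section 6.* Proof of the sharpness statements in Theorems 1 and 2.
- *Sections 7 and 8.* Proofs of Theorem 3 and Corollary 4.
- *Section 9.* An extension to Riesz transforms on $\mathbb R^n$ (Theorem 13).

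## 2. Domination of the Carleson operator by linear operators

The letters $c,C$ denote positive absolute constants, unless a subscript shows otherwise. If $I$ is an interval, $3I$ is the concentric interval of triple length.

The function $(e^{i\xi y}-1)/y$ belongs to $L^{r'}$ and depends continuously on $\xi$ in that space. Hence, at every point where $Hf(x)$ exists, $H_\xi f(x)$ exists for all $\xi$ and is continuous in $\xi$. So $\mathcal Cf$ and $\mathcal Sf$ are measurable, and $\mathcal Sf\le\mathcal Cf$.

We treat the two operators together by setting
$$\mathbf H_\xi f=(H_\xi f,\,H_{-\xi}f)\in\mathbb C^2,\qquad\|(z,w)\|=\max\{|z|,|w|\},$$
$$Vf(x)=\sup_{K}\ \sup_{\xi_0<\dots<\xi_K}\Big(\sum_{k=1}^K\|\mathbf H_{\xi_k}f(x)-\mathbf H_{\xi_{k-1}}f(x)\|^3\Big)^{1/3}.$$

We use two results from time-frequency analysis. The first is the Carleson–Hunt theorem on the line:
$$\|\mathcal Cf\|_r\le C_r\|f\|_r,\qquad1<r<\infty.\tag{8}$$
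The second is due to Oberlin, Seeger, Tao, Thiele and Wright [OSTTW]. If $q>2$, $q'<m<\infty$ and $f$ is a Schwartz function, then the $q$-variation in $\xi$ of $\int_{-\infty}^\xi\hat f(\eta)e^{i\eta x}d\eta$ has $L^m(dx)$ norm at most $C_{q,m}\|f\|_m$. Since $H_\xi$ has multiplier $i\,\mathrm{sgn}(\xi-\eta)$, the case $q=3$ gives
$$\|Vf\|_m\le C_m\|f\|_m,\qquad\tfrac32<m<\infty.\tag{9}$$

All the upper bounds in this paper rest on the following result.

**Theorem 5.** *Let $f\in C_c^\infty(\mathbb R)$ with $|f|\le1$. There is an at most countable family of intervals $I_j$ and real numbers $\xi_j\neq0$ such that, with $f_j=f\chi_{3I_j}$, for every $x\in\mathbb R$*
$$\mathcal Cf(x)\le13+\sup_{j:\,x\in I_j}|H_{\xi_j}f_j(x)|,\qquad\mathcal Sf(x)\le13+\sup_{j:\,x\in I_j}|S_{\xi_j}f_j(x)|,\tag{10}$$
*and*
$$\sum_j|I_j|\le C_r\|f\|_r^r,\qquad1<r<\infty.\tag{11}$$

An empty supremum is understood to be $0$. The same interval may occur with several frequencies, and it is counted in (11) each time.

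## 3. Proof of Theorem 5: Overview and preliminary lemmas

Fix $f$ as in Theorem 5. We use the tiles and the order relation of [F]. A *tile* is a product $P=I_P\times\omega_P$ of half-open dyadic intervals with $|I_P||\omega_P|=1$. We write $P\prec P'$ if $I_P\subsetneq I_{P'}$ and $\omega_{P'}\subset\omega_P$. Let $\xi_P$ be the center of $\omega_P$, which is never $0$, and put
$$L_P(x)=\mathbf H_{\xi_P}(f\chi_{3I_P})(x),\qquad x\in I_P.$$

The plan is as follows. Given $(x,\xi)$, we descend through the tiles containing this point until $L_P(x)$ first differs from $\mathbf H_\xi f(x)$ by a fixed amount. At that moment $L_P(x)$ still approximates $\mathbf H_\xi f(x)$. At the same time, $\mathbf H_\eta f$ must move by a fixed amount as $\eta$ runs over $\omega_P$, and this happens at *every* point of $I_P$. After redundant tiles are discarded, $Vf$ controls how many are left. The use of variation norms to bound the size of a net of values goes back to Bourgain [B].

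**Lemma 6.** *Let $P=I\times\omega$ be a tile, $x\in I$ and $\xi\in\omega$.*

*(a) $\|\mathbf H_\xi(f\chi_{3I})(x)-L_P(x)\|\le1$.*

*(b) Let $g=f$, or $g=f\chi_{3J}$ for a dyadic interval $J\supseteq I$. Then any two values of the function $\|\mathbf H_\xi g-L_P\|$ on $I$ differ by at most $3$.*

*(c) $\big\|L_P(x)-\frac1{|\omega|}\int_\omega\mathbf H_\eta f(x)\,d\eta\big\|\le3$.*

*(d) If $P\prec P'$ and $|I_{P'}|=2|I|$, then $\|L_{P'}(x)-L_P(x)\|\le2$.*

*(e) If $|I|\ge\|f\|_1$, then $\|\mathbf H_\xi f(x)-L_P(x)\|\le2$.*

**Proof.** Let $\ell=|I|$. Note that $|x-y|\ge\ell$ for $y\notin3I$.

(a) We have $|e^{\pm i\xi u}-e^{\pm i\xi_Pu}|\le|u|/\ell$. The difference is therefore at most $|3I|/(\pi\ell)<1$.

(b) Write $g=f\chi_{3I}+g'$, where $g'$ vanishes on $3I$ and $|g'|\le1$. On $I$, the functions
$$e^{\mp i\xi x}H_{\pm\xi}g'(x)=\frac1\pi\int\frac{g'(y)e^{\mp i\xi y}}{x-y}\,dy$$
have derivative at most $\frac1\pi\int_{|u|\ge\ell}u^{-2}du=\frac2{\pi\ell}$ in absolute value. Hence $\|\mathbf H_\xi g'\|$ varies by less than $1$ on $I$. By (a), it is within $1$ of $\|\mathbf H_\xi g-L_P\|$ at each point of $I$.

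(c) By (a), the average of $\mathbf H_\eta(f\chi_{3I})(x)$ over $\omega$ is within $1$ of $L_P(x)$. The average of $e^{\pm i\eta u}$ over $\omega$ is at most $2\ell/|u|$ in modulus. So the rest of $f$ contributes at most $\frac1\pi\int_{|u|\ge\ell}2\ell u^{-2}du=\frac4\pi<2$.

(d) Apply (a) with $\xi=\xi_{P'}$. The set $3I_{P'}\setminus3I$ has measure $3\ell$, so it contributes at most $3/\pi<1$.

(e) The part of $f$ outside $3I$ contributes at most $\|f\|_1/(\pi\ell)<1$. Now use (a). ///

Call a tile $P$ *active* if
$$\|\mathbf H_\xi f(x)-L_P(x)\|>7\qquad\text{for some }(x,\xi)\in P.$$
By Lemma 6(e), every active tile satisfies $|I_P|<\|f\|_1$.

**Lemma 7.** *If $P$ is active, then for every $x\in I_P$ there are $\xi,\eta\in\omega_P$ with $\|\mathbf H_\xi f(x)-\mathbf H_\eta f(x)\|>1$.*

**Proof.** Take $\xi$ as in the definition. By Lemma 6(b), $\|\mathbf H_\xi f(x)-L_P(x)\|>4$ for all $x\in I_P$. By Lemma 6(c), $\mathbf H_\xi f(x)$ is then at distance greater than $1$ from the average of $\mathbf H_\eta f(x)$ over $\omega_P$. ///

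**Lemma 8.** *If $\|\mathbf H_\xi f(x)\|>9$, there is an active tile $P$ containing $(x,\xi)$ such that $\|\mathbf H_\xi f(x)-L_P(x)\|\le9$.*

**Proof.** For $k\in\mathbb Z$ let $P_k=I_k\times\omega_k$ be the tile containing $(x,\xi)$ with $|I_k|=2^k$, and let
$$d_k=\|\mathbf H_\xi f(x)-L_{P_k}(x)\|.$$
By Lemma 6(e), $d_k\le2$ for large $k$. By Lemma 6(d), $|d_{k+1}-d_k|\le2$.

We have $f(y)e^{\pm i\xi(x-y)}=f(x)+O(|x-y|)$, and the distances from $x$ to the endpoints of $3I_k$ lie between $2^k$ and $2^{k+1}$. Therefore
$$\|\mathbf H_\xi(f\chi_{3I_k})(x)\|\le\frac{\log2}\pi+o(1),\qquad k\to-\infty.$$
By Lemma 6(a), $\|L_{P_k}(x)\|\le2$ for all sufficiently negative $k$, and then $d_k>7$.

Let $k$ be the largest integer with $d_k>7$. Then $P_k$ is active, and $d_k\le d_{k+1}+2\le9$. ///

## 4. Proof of Theorem 5

*Selection of the tiles.* The lengths $|I_P|$ of the active tiles are bounded above, so we can treat these tiles one length at a time, in decreasing order. We select an active tile $P$ unless there is an already selected tile $P'\succ P$ with
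$$\sup_{I_P}\|L_{P'}-L_P\|\le4 .$$
The family $\mathcal P$ of selected tiles has two properties.

(i) For every active $P$ there is $P'\in\mathcal P$, possibly $P$ itself, with $I_P\subseteq I_{P'}$ and $\|L_{P'}-L_P\|\le4$ on $I_P$.

(ii) If $P,P'\in\mathcal P$ and $P\prec P'$, then $\|L_{P'}-L_P\|>1$ at every point of $I_P$.

Property (i) is the selection rule. For (ii), the rule gives a point of $I_P$ where $\|L_{P'}-L_P\|>4$. We then apply Lemma 6(b) with $\xi=\xi_{P'}$ and $g=f\chi_{3I_{P'}}$.

The family in Theorem 5 consists of the pairs $(I_P,\xi_P)$ with $P\in\mathcal P$.

*Proof of (10).* Fix $x$ and $\xi$. By Lemma 8 and (i), either $\|\mathbf H_\xi f(x)\|\le9$, or there is $P\in\mathcal P$ with $x\in I_P$ and
$$\|\mathbf H_\xi f(x)-L_P(x)\|\le13 .$$
The linear forms $(z,w)\mapsto z$ and $(z,w)\mapsto(z-w)/2i$ have norm $1$. Applying them gives the two inequalities in (10).

*Proof of (11).* We claim that
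$$\sum_{P\in\mathcal P}\chi_{I_P}\le9^4\,(Vf)^7\chi_{\{Vf>1\}}.\tag{12}$$
Fix $x$ and put $v=Vf(x)$, which is finite because $\hat f\in L^1$. Let $\mathcal P_x$ be the set of selected tiles with $x\in I_P$, and suppose it is not empty. Then $v>1$ by Lemma 7.

A tile in $\mathcal P_x$ is determined by its interval $\omega_P$. The lengths of these intervals are bounded below, so each of them contains one that is minimal under inclusion. The minimal intervals are pairwise disjoint. By Lemma 7, each contains two frequencies at which the values of $\mathbf H_\xi f(x)$ differ by more than $1$. Hence there are at most $v^3$ minimal intervals.

Now fix a minimal interval, and consider the tiles of $\mathcal P_x$ whose frequency interval contains it. They are totally ordered by $\prec$. By (ii), the corresponding points $L_P(x)\in\mathbb C^2$ have mutual distances greater than $1$. By Lemma 6(c), they all lie within distance $v+3\le4v$ of $\mathbf H_0f(x)$.

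The balls of radius $\frac12$ about these points are disjoint and lie in a ball of radius $\frac92v$. Comparing volumes in $\mathbb R^4$, we see that there are at most $(9v)^4$ of them. This proves (12).

Finally let $m=\max\{7,r\}$. By (12), (9) and the bound $|f|\le1$,
$$\sum_{P\in\mathcal P}|I_P|\le9^4\|Vf\|_m^m\le C_r\|f\|_m^m\le C_r\|f\|_r^r .$$
///

## 5. Proof of the inequalities in Theorems 1 and 2

Theorem 5 reduces the problem to a single frequency. Modulation produces complex functions, and the Dirichlet kernel produces two of them. We therefore need a form of Zygmund's estimate for pairs of complex functions, with no loss at the critical exponent. The proof adapts the classical argument with analytic functions of positive real part.

**Lemma 9.** *Let $a,b$ be complex measurable functions supported in a bounded interval $J$, with $|a|+|b|\le1$. Then for all $t\ge0$*
$$\big|\{x\in J:\ |Ha(x)|+|Hb(x)|>t\}\big|\le C|J|\,e^{-\pi t/2}.$$

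**Proof.** We may assume that $J=[-1,1]$ and $t\ge4$. Regard $a$ as a function with values in $\mathbb R^2$. In the upper half-plane define the holomorphic, $\mathbb C^2$-valued function
$$w(z)=\frac i\pi\int\frac{a(y)}{z-y}\,dy=u(z)+iv(z),\qquad u,v\in\mathbb R^2 .$$
Here $u$ is the Poisson integral of $a$, and the boundary values of $v$ satisfy $|v|=|Ha|$ a.e.

Let $\zeta$ be either square root of $w_1^2+w_2^2=|u|^2-|v|^2+2i\,u\cdot v$. Then
$$(\operatorname{Re}\zeta)^2-(\operatorname{Im}\zeta)^2=|u|^2-|v|^2,\qquad(\operatorname{Re}\zeta)^2+(\operatorname{Im}\zeta)^2\le|u|^2+|v|^2 .$$
Since $|u|\le1$, it follows that
$$|\operatorname{Re}\zeta|\le|u|,\qquad|\operatorname{Im}\zeta|\ge|v|-1.\tag{13}$$
Define $u',v',\zeta'$ in the same way from $b$. We have $|u|+|u'|\le1$, so $|\operatorname{Re}(\zeta\pm\zeta')|\le1$. Consider
$$G=\cos\frac{\pi\zeta}2\,\cos\frac{\pi\zeta'}2=\frac12\cos\frac{\pi(\zeta+\zeta')}2+\frac12\cos\frac{\pi(\zeta-\zeta')}2 .$$
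The cosine is even, so $G$ does not depend on the choice of square roots, and it is holomorphic. The second expression shows that $\operatorname{Re}G\ge0$. Also $|G(i)|\le C$.

For $\lambda>0$ the harmonic function $\operatorname{Re}\frac G{G+\lambda}$ takes values in $[0,1]$, and it is at least $\frac12$ where $|G|\ge\lambda$. Its value at $i$ is at most $|G(i)|/\lambda$. The Poisson formula at $i$ gives, for the boundary values,
$$|\{x\in J:|G(x)|\ge\lambda\}|\le C/\lambda.\tag{14}$$

If $|v|\ge2$, then (13) gives
$$\Big|\cos\frac{\pi\zeta}2\Big|\ge\sinh\Big(\frac\pi2|\operatorname{Im}\zeta|\Big)\ge ce^{\pi|v|/2},$$
and similarly for $\zeta'$. So (14) gives the required bound for the part of the set where both $|Ha|\ge2$ and $|Hb|\ge2$.

Where $|Hb|<2$ we have $|Ha|>t-2\ge2$, and we use (14) for the pair $(a,0)$. The case $|Ha|<2$ is symmetric. ///

The next lemma is the source of the additional factor $2/\pi$ for the Dirichlet kernel.

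**Lemma 10.** *Let $f$ be bounded with compact support, $\xi>0$, and $\phi_\xi=\frac\xi{2\pi}\chi_{[-\pi/\xi,\pi/\xi]}$. Put*
$$a=\phi_\xi*(e^{-i\xi\,\cdot}f),\qquad b=\phi_\xi*(e^{i\xi\,\cdot}f).$$
*Then*
$$S_\xi f=\frac1{2i}\big(e^{i\xi x}Ha-e^{-i\xi x}Hb\big)+\rho_\xi*f,\qquad\|\rho_\xi\|_1\le C.\tag{15}$$
*If $|f|\le1$, then*
$$|a|\le1,\qquad|b|\le1,\qquad|a|+|b|\le\frac4\pi,\tag{16}$$
*and $Ha$, $Hb$ vary by at most $C$ on every interval of length $\pi/\xi$.*

**Proof.** By dilation we may take $\xi=1$. The function
$$k(y)=H\phi_1(y)=\frac1{2\pi^2}\log\Big|\frac{y+\pi}{y-\pi}\Big|$$
is locally integrable, and it equals $\frac1{\pi y}+O(|y|^{-3})$ at infinity. We have $Ha=k*(e^{-i\,\cdot}f)$ and $Hb=k*(e^{i\,\cdot}f)$. So (15) holds with
$$\rho_1(y)=\Big(\frac1{\pi y}-k(y)\Big)\sin y\in L^1 .$$
The last assertion of the lemma follows from $\|k(\cdot+y)-k\|_1\le C$ for $|y|\le\pi$.

The first two bounds in (16) are clear. For the third, fix $x$ and choose unimodular $\lambda,\mu$ with $|a(x)|+|b(x)|=\lambda a(x)+\mu b(x)$. This quantity is at most
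$$\frac1{2\pi}\int_{x-\pi}^{x+\pi}|\lambda e^{-iy}+\mu e^{iy}|\,dy=\frac1{2\pi}\int_0^{2\pi}2|\cos y|\,dy=\frac4\pi .$$
///

**Lemma 11.** *Let $f$ be supported in a bounded interval $J$, with $|f|\le1$. For all $\xi\neq0$ and $t\ge1$,*
$$\big|\{x\in J:|S_\xi f(x)|>t\}\big|\le C|J|\,t^{-1/2}e^{-\pi^2t/4}.$$

**Proof.** Call this set $E$. We may assume that $\xi=1$ and that $t$ is large. We may also assume $|J|\ge1$, because $|S_1f|\le|J|/\pi$.

Let $a,b$ be as in Lemma 10. They are supported in the interval $J'$ obtained by extending $J$ by $\pi$ on each side. Write $X=|Ha|$ and $Y=|Hb|$. By Lemma 9 and (16), for $u\ge0$,
$$|J'\cap\{X+Y>u\}|\le C|J|e^{-\pi^2u/8},\qquad|J'\cap\{\max(X,Y)>u\}|\le C|J|e^{-\pi u/2}.\tag{17}$$

Suppose that $x+y\in E$ with $0\le y\le\pi$. Then $x\in J'$, and Lemma 10 gives
$$|e^{2i(x+y)}Ha(x)-Hb(x)|>s,\qquad s:=2t-C\ge t .$$
Averaging over $y$ we obtain $|E|\le\int_{J'}\nu(x)\,dx$. Here $\nu(x)$ is the proportion of angles $\varphi\in[-\pi,\pi]$ such that
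$$|Xe^{i\varphi}+Y|^2=(X+Y)^2-4XY\sin^2\frac\varphi2>s^2.\tag{18}$$

By (17), the points where $\max(X,Y)>\frac9{10}s$ contribute at most $C|J|e^{-9\pi s/20}$.

At any other point with $\nu>0$ we have $s<X+Y\le2s$ and $X,Y>s/10$. Then (18) forces $\sin^2\frac\varphi2\le75(X+Y-s)/s$. Since $|\varphi|/\pi\le|\sin\frac\varphi2|$, we get
$$\nu\le9\,s^{-1/2}(X+Y-s)_+^{1/2}.$$
By the first bound in (17), the integral of $(X+Y-s)_+^{1/2}$ over $J'$ is at most $C|J|e^{-\pi^2s/8}$.

Because $\frac{9\pi}{20}>\frac{\pi^2}8$, we conclude that $|E|\le C|J|s^{-1/2}e^{-\pi^2s/8}$, which is the claim. ///

**Proof of (5) and (6).** For $1\le t\le26$ both inequalities follow from (8) and Chebyshev's inequality.

Let $t>26$ and assume first that $f\in C_c^\infty$. Take the family of Theorem 5, and note that $|H_{\xi_j}f_j|=|H(e^{-i\xi_j\cdot}f_j)|$. Lemma 9, with $J=3I_j$ and $b=0$, gives
$$|\{\mathcal Cf>t\}|\le\sum_j|\{x\in I_j:|H_{\xi_j}f_j(x)|>t-13\}|\le Ce^{-\pi t/2}\sum_j|I_j| .$$
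Together with (11) this is (5). Using Lemma 11 in place of Lemma 9 we get (6).

For general $f$, choose $g_k\in C_c^\infty$ with $|g_k|\le1$ and $g_k\to f$ in $L^r$. If $T$ is $\mathcal C$ or $\mathcal S$, then $|Tg_k-Tf|\le T(g_k-f)\to0$ in $L^r$ by (8). We pass to an a.e. convergent subsequence and apply Fatou's lemma. ///

**Proof of (3) and (4).** Extend $f$ periodically, and let $\tilde f=f\chi_{[-2\pi,2\pi]}$. The function $\frac1{2\pi\sin(y/2)}-\frac1{\pi y}$ is bounded for $|y|\le\pi$, and $\frac1{\pi y}$ is bounded for $|y|\ge\pi$. Comparing kernels, we get
$$|s_Nf(x)-S_{N+1/2}\tilde f(x)|\le C\|f\|_{L^1(\mathbb T)},\qquad x\in\mathbb T.\tag{19}$$
If $|f|\le1$, then $Mf\le\mathcal S\tilde f+C$ on $\mathbb T$. So (3) follows from (6) for large $t$, and it is trivial for bounded $t$.

By (3), the integral in (4) is at most
$$C+C\int_1^\infty t^{-1/2}e^{-(1-\theta)\pi^2t/4}dt\le C(1-\theta)^{-1/2}.$$
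///

## 6. Proof of the sharpness statements in Theorems 1 and 2

As in the computation of the Lebesgue constants, the test functions are built from square waves.

**Lemma 12.** *Let $h$ be real, bounded and supported in $[-1,1]$. Put $\xi_N=N+\frac12$ and*
$$f_N(y)=h(y)\,\mathrm{sgn}(\sin\xi_Ny).$$
*Let $U_N$ denote either $S_{\xi_N}f_N$ or $s_Nf_N$. Then on $[-1,1]$*
$$U_N(x)=-\frac2\pi\cos(\xi_Nx)\,Hh(x)+r_N(x)+e_N(x).\tag{20}$$
*Here $\|r_N\|_{L^p(-1,1)}\le C_0\|h\|_p$ for $1\le p\le\infty$, with $C_0$ absolute, and $e_N\to0$ in $L^p$ for $1<p<\infty$.*

**Proof.** Apply Lemma 10 to $f_N$ with $\xi=\xi_N$. In this case $b=\bar a$, so the main term in (15) is $\operatorname{Im}(e^{i\xi x}Ha)$. The mean of $e^{-i\xi y}\,\mathrm{sgn}(\sin\xi y)$ over a period is $-2i/\pi$. Hence
$$\Big|a(x)+\frac{2i}\pi h(x)\Big|\le\int\phi_\xi(y)\,|h(x-y)-h(x)|\,dy,$$
and the right side tends to $0$ in $L^p$. Since $H$ is bounded on $L^p$, this proves (20) for $S_{\xi_N}f_N$.

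The comparison of kernels used for (19) gives $|s_Nf_N-S_{\xi_N}f_N|\le C\|h\|_1$ on $[-1,1]$. This difference can be included in $r_N$. ///

Now take $h(y)=\mathrm{sgn}(y)\chi_{[-1,1]}(y)$. Then
$$|Hh(x)|=\frac1\pi\log\frac{1-x^2}{x^2}\ge\frac2\pi\log\frac1{2|x|},\qquad0<|x|\le\frac12 .$$
Since $\mathcal Ch\ge|Hh|$ and $\|h\|_r^r=2$, inequality (5) is reversed for $f=h$.

Given $t\ge1$, put $u=t+C_0+2$ and $J_t=\{|x|\le\frac12e^{-\pi^2u/4}\}$. On $J_t$ we have $\frac2\pi|Hh|\ge u$. By (20), $|U_N|>t$ at almost every point of $J_t$ where $|\cos\xi_Nx|\ge1-1/u$ and $|e_N|<1$.

The first condition holds on a proportion at least $cu^{-1/2}$ of each period. The second fails on a set whose measure tends to $0$. Therefore
$$\liminf_{N\to\infty}\big|\{x\in J_t:|U_N(x)|>t\}\big|\ge c\,t^{-1/2}e^{-\pi^2t/4}.\tag{21}$$
This reverses (3) and (6).

The sequence $f_N$ does not depend on $t$. So (21) and Fatou's lemma give, for $\frac12\le\theta<1$,
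$$\liminf_{N\to\infty}\int_{\mathbb T}e^{\theta\pi^2|s_Nf_N|/4}dx\ge c\int_1^\infty t^{-1/2}e^{-(1-\theta)\pi^2t/4}dt\ge c(1-\theta)^{-1/2}.$$
This reverses (4), the case $\theta<\frac12$ being trivial. The intervals $J_t$ shrink to the origin, so the same argument with $\theta=1$ shows that
$$\int_{-\delta}^\delta e^{\pi^2|s_Nf_N|/4}dx\to\infty\qquad\text{for every }\delta>0.\tag{22}$$

It remains to find a single function for which the integral is infinite. Let $\mathcal B$ be the closed unit ball of $L^\infty(\mathbb T)$. It is complete in the $L^1$ metric. By Fatou's lemma the sets
$$\mathcal B_k=\Big\{f\in\mathcal B:\int_{\mathbb T}e^{\pi^2Mf/4}dx\le k\Big\}$$
are closed.

Given $g\in\mathcal B$ and a small $\delta>0$, let $g_N$ equal $f_N$ on $(-2\delta,2\delta)$ and $g$ elsewhere. Then $\|g_N-g\|_1\le8\delta$. Since $g_N-f_N$ vanishes on $(-2\delta,2\delta)$, we have $|s_N(g_N-f_N)|\le C/\delta$ on $(-\delta,\delta)$. By (22), $g_N\notin\mathcal B_k$ for large $N$.

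So each $\mathcal B_k$ has empty interior, and by Baire's theorem their union is not all of $\mathcal B$. ///

## 7. Proof of Theorem 3

We pass from sets to functions by a layer decomposition, as in [SW] and [OW]. Suppose first that $|f|\le\chi_E$, with $|E|<\infty$, and put $u=|E|/\tau$.

If $u\le1$, then Hölder's inequality and (8) give
$$(Tf)^{**}(\tau)\le\tau^{-1/r}\|Tf\|_r\le C_ru^{1/r}.$$

If $u\ge1$, then Theorem 2 gives, for every $t\ge1$,
$$(Tf)^{**}(\tau)\le t+\frac1\tau\int_t^\infty|\{Tf>s\}|\,ds\le t+Cu\,t^{-\kappa}e^{-t/A}.$$
Choose $t=1+A\log u-A\kappa\log(1+\log u)$. Then $t\ge1+\frac A2\log u$ and $ue^{-t/A}\le(1+\log u)^\kappa$. So the last term is bounded by an absolute constant.

We have shown that $(Tf)^{**}(\tau)\le\Psi(|E|/\tau)$, where, for a large enough $C_r$,
$$\Psi(u)=\begin{cases}C_ru^{1/r},&0\le u\le1,\\ C_r+A\log u-A\kappa\log(1+\log u),&u\ge1.\end{cases}$$
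This function is continuous and increasing, and $\Psi(0)=0$.

A simple function in $L^p$ can be written as a finite sum $f=\sum_jc_j\frac f{|f|}\chi_{E_j}$, with $c_j>0$ and nested sets $E_j$. Then $f^*=\sum_jc_j\chi_{[0,|E_j|)}$. Both $T$ and the map $g\mapsto g^{**}$ are subadditive, so
$$(Tf)^{**}(\tau)\le\sum_jc_j\Psi(|E_j|/\tau)=\int_0^\infty f^*(\tau u)\,\Psi'(u)\,du.\tag{23}$$

For general $f\in L^p$, take simple functions $g_k\to f$ in $L^p$ with $|g_k|\le|f|$. By (8), $(Tg_k)^{**}(\tau)\to(Tf)^{**}(\tau)$. Since $g_k^*\le f^*$, the bound by the last integral in (23) holds for $f$ as well. This is (7).

The optimality of $A$ and $\kappa$ is proved at the end of the next section. ///

## 8. Proof of Corollary 4

*Upper bounds.* Take $r=3/2$ and $p\ge2$. By (23) and Minkowski's inequality,
$$\|T\|_{L^p\to L^p}\le\int_0^\infty u^{-1/p}\Psi'(u)\,du\le C+Ap-A\kappa\int_0^\infty\frac{e^{-v/p}}{1+v}\,dv .$$
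The last integral is at least $\int_0^p\frac{1-v/p}{1+v}dv\ge\log p-1$. Hence
$$\|T\|_{L^p\to L^p}\le Ap-A\kappa\log p+C.\tag{24}$$
By (19), we have $\|M\|_{L^p\to L^p}\le2^{1/p}\|\mathcal S\|_{L^p\to L^p}+C$. Since $2^{1/p}=1+O(1/p)$, the upper bound for $M$ follows, and with it the upper bound for every $s_N$.

*Lower bounds.* By Pichorides' theorem [P], the norm of $H$ on real $L^p(\mathbb R)$, $p\ge2$, is $\cot\frac\pi{2p}$. This exceeds $\frac{2p}\pi-1$, which settles the case of $\mathcal C$.

For the other operators, choose a real $h\in C_c^\infty$ with $\|Hh\|_p>(\frac{2p}\pi-1)\|h\|_p$. After a dilation, $h$ is supported in $[-1,1]$, and the inequality still holds with $\|Hh\|_{L^p(-1,1)}$ on the left.

As $N\to\infty$, the norm of $\cos(\xi_Nx)Hh(x)$ in $L^p(-1,1)$ tends to $m_p\|Hh\|_{L^p(-1,1)}$, where
$$m_p=\Big(\frac1\pi\int_0^\pi|\cos x|^pdx\Big)^{1/p}\ge(cp^{-1/2})^{1/p}\ge1-\frac{\log p}{2p}-\frac Cp .$$
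Since $\|f_N\|_p=\|h\|_p$, Lemma 12 gives
$$\liminf_{N\to\infty}\frac{\|U_N\|_p}{\|f_N\|_p}\ge\frac2\pi\,m_p\Big(\frac{2p}\pi-1\Big)-C_0\ge\frac4{\pi^2}p-\frac2{\pi^2}\log p-C .$$
This proves the lower bounds for $\sup_N\|s_N\|_{L^p\to L^p}$, for $M$ and for $\mathcal S$.

Finally, suppose that (7) held for some $r$ with a smaller $A$, or with the same $A$ and a larger $\kappa\le1$. The computation leading to (24), carried out for $p\ge2r$, would contradict these lower bounds as $p\to\infty$. Values $\kappa>1$ are then excluded as well, since they give a stronger inequality. This completes the proof of Theorem 3. ///

## 9. Maximally modulated Riesz transforms on $\mathbb R^n$

The Riesz transform $R_j$ has kernel $c_ny_j|y|^{-n-1}$, with $c_n=\Gamma(\frac{n+1}2)\pi^{-(n+1)/2}$. For $f\in C_c^\infty(\mathbb R^n)$ let
$$\mathcal R_jf=\sup_{\xi\in\mathbb R^n}\big|R_j(e^{-i\langle\xi,\cdot\rangle}f)\big| .$$
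Sjölin [S] proved that operators of this type are bounded on $L^r$, $1<r<\infty$. We extend $\mathcal R_j$ to $L^r$ by continuity.

**Theorem 13.** *Let $1<r<\infty$, $f\in L^r(\mathbb R^n)$ and $|f|\le1$. Then*
$$|\{\mathcal R_jf>t\}|\le C_r\,e^{-\pi t/2}\|f\|_r^r,\qquad t\ge2,\tag{25}$$
*and the exponent $\pi/2$ cannot be increased. Moreover $\|\mathcal R_j\|_{L^p\to L^p}=\frac2\pi p+O(1)$ for $p\ge2$. All constants are independent of $n$.*

**Proof.** By approximation we may assume $f\in C_c^\infty$. For $e\in S^{n-1}$, let $\mathcal C^e$ be the Carleson operator acting along the lines parallel to $e$. The method of rotations gives
$$\mathcal R_jf\le\int_{S^{n-1}}\mathcal C^ef\,d\mu(e),\qquad d\mu(e)=\frac\pi2c_n|e_j|\,de .$$
Here $\mu$ is a probability measure, because $c_n\int_{S^{n-1}}|e_j|\,de=2/\pi$. By Jensen's inequality, and by (5) applied on each line,
$$|\{\mathcal R_jf>t\}|\le\int_{S^{n-1}}\int_{\mathbb R^n}\big(\mathcal C^ef-(t-1)\big)_+\,dx\,d\mu(e)\le C_re^{-\pi t/2}\|f\|_r^r .$$

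Similarly $\|\mathcal R_j\|_{L^p\to L^p}\le\|\mathcal C\|_{L^p\to L^p}\le\frac2\pi p+C$. The matching lower bound follows from the identity $\|R_j\|_{L^p\to L^p}=\cot\frac\pi{2p}$, $p\ge2$, proved in [IM]. A larger exponent in (25) would contradict that identity for large $p$, by the arguments of Sections 7 and 8. ///

For $R_j$, formula (1) at $\alpha=0$ gives $n\pi/2$. Thus, for $n\ge2$, the sharp constant at order zero is not in general the limit of the constants of [FM].

## References

[A] Adams D.R., *A sharp inequality of J. Moser for higher order derivatives*, Ann. of Math. **128** (1988), 385–398.

[AAB] Agazzi A., Astala K., Bañuelos R., et al., *Sharp higher integrability theory, Part I: The $L^p$-norm of the Beurling–Ahlfors transform*, preprint (2026), arXiv:2609.28311.

[As] Astala K., *Area distortion of quasiconformal mappings*, Acta Math. **173** (1994), 37–60.

[B] Bourgain J., *Pointwise ergodic theorems for arithmetic sets*, Publ. Math. IHÉS **69** (1989), 5–45.

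[C] Carleson L., *On convergence and growth of partial sums of Fourier series*, Acta Math. **116** (1966), 135–157.

[DL] Di Plinio F., Lerner A.K., *On weighted norm inequalities for the Carleson and Walsh–Carleson operator*, J. London Math. Soc. **90** (2014), 654–674.

[F] Fefferman C., *Pointwise convergence of Fourier series*, Ann. of Math. **98** (1973), 551–571.

[FM] Fontana L., Morpurgo C., *Sharp exponential integrability for critical Riesz potentials and fractional Laplacians on $\mathbb R^n$*, Nonlinear Anal. **167** (2018), 85–122.

[GTT] Grafakos L., Tao T., Terwilleger E., *$L^p$ bounds for a maximal dyadic sum operator*, Math. Z. **246** (2004), 321–337.

[H] Hunt R.A., *On the convergence of Fourier series*, in: Orthogonal Expansions and their Continuous Analogues, Southern Illinois Univ. Press, 1968, 235–255.

[IM] Iwaniec T., Martin G., *Riesz transforms and related singular integrals*, J. Reine Angew. Math. **473** (1996), 25–57.

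[LT] Lacey M., Thiele C., *A proof of boundedness of the Carleson operator*, Math. Res. Lett. **7** (2000), 361–370.

[NV] Norrbo D., Virtanen J., *Sharp exponential integrability of conjugate functions*, preprint (2026), arXiv:2609.05348.

[OSTTW] Oberlin R., Seeger A., Tao T., Thiele C., Wright J., *A variation norm Carleson theorem*, J. Eur. Math. Soc. **14** (2012), 421–464.

[OW] O'Neil R., Weiss G., *The Hilbert transform and rearrangement of functions*, Studia Math. **23** (1963), 189–198.

[P] Pichorides S.K., *On the best values of the constants in the theorems of M. Riesz, Zygmund and Kolmogorov*, Studia Math. **44** (1972), 165–179.

[S] Sjölin P., *Convergence almost everywhere of certain singular integrals and multiple Fourier series*, Ark. Mat. **9** (1971), 65–90.

[SW] Stein E.M., Weiss G., *An extension of a theorem of Marcinkiewicz and some of its applications*, J. Math. Mech. **8** (1959), 263–284.

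[Z] Zygmund A., *Trigonometric Series*, 2nd ed., Cambridge Univ. Press, 1959.
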